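\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[totalwidth=16cm,totalheight=23cm]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CC}{{\mathcal{CC}}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\Lie}{{\mathcal L}}
\newcommand{\Mh}{\widehat M}
\newcommand{\dr}{\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\newtheorem{prop}{Proposition}[section]
\newtheorem{df}[prop]{Definition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{question}[prop]{Question}

\begin{document}

\title{The Ahlfors--Bers theorem for convex co-compact manifolds with particles}
\author{Claude}
\date{Autonomous unpublished manuscript}
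\maketitle

\begin{abstract}
We study non-elementary convex co-compact hyperbolic 3-manifolds with ``particles'', that is, with cone singularities along infinite lines. When the cone angles are at most $\pi$, we prove that in each topological type the metric is determined by the angles and by the conformal structure at infinity, and that this conformal structure can be chosen freely. Lecuire and Schlenker had proved this for quasifuchsian manifolds with angles less than $\pi$. Among the angles less than $\pi$, those which occur form an explicit convex polyhedron.

We also show that two such metrics, with the same angles and $K$-quasiconformal boundaries, are $K^C$-bilipschitz for an absolute constant $C$. Finally, the bound $\pi$ is optimal: for every angle in $(\pi,2\pi)$, double uniformization fails for some quasifuchsian manifolds with particles of that angle.
\end{abstract}

\tableofcontents

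\section{Introduction}

\subsection{Hyperbolic manifolds with particles}

\paragraph{The non-singular case.}
Let $N$ be a compact 3-manifold whose interior carries a convex co-compact hyperbolic metric. Each such metric induces a conformal structure on $\dr N$. The Ahlfors--Bers theorem, completed by Kra, Marden and Maskit, says that this identifies the space of those metrics, up to isotopy, with the Teichm\"uller space of $\dr N$. When $N$ is the product of a closed surface by an interval, it is the double uniformization theorem of Bers. Reimann \cite{Re} gave a quantitative version: a $K$-quasiconformal deformation at infinity comes from a $K^{3/2}$-bilipschitz deformation of the metric, see \cite[Theorem 5.1]{BB1}.

The classical proofs use the action of a discrete group on the Riemann sphere. Our aim is to obtain such results in the presence of cone singularities, when the holonomy is in general not discrete.

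\paragraph{Cone singularities.}
For $\alpha>0$, let $H^3_\alpha$ be the completion of the metric
$$ dr^2+\sinh^2 r\,d\varphi^2+\cosh^2 r\,dz^2,\qquad r>0,\quad \varphi\in\R/\alpha\Z,\quad z\in\R. $$
Taking $\varphi\in\R$ defines $H^3_\infty$. For finite $\alpha$, rescaling $\varphi$ gives a bilipschitz identification of $H^3_\alpha$ with $H^3=H^3_{2\pi}$, and so a compactification $\overline H{}^3_\alpha$ which is a closed ball.

In the whole paper, $N$ is a compact, connected, oriented 3-manifold with interior $M$, and $\Sigma=\Sigma_1\cup\dots\cup\Sigma_n$ is a union of $n\geq1$ disjoint, properly embedded, tame arcs. We make the usual non-elementarity assumption that \emph{each component of $\dr N\setminus\Sigma$ has negative Euler characteristic}. The boundary may be compressible, and the arcs may be knotted.

\begin{df}
Let $\theta\in(0,2\pi)^n$. A {\bf convex co-compact metric with particles} of angles $\theta$ on $(N,\Sigma)$ is a hyperbolic metric $g$ on $M\setminus\Sigma$ such that $N$ is covered by charts, isometric on $M\setminus\Sigma$, of two kinds. Those of the first kind map open subsets of $N\setminus\Sigma$ onto open subsets of $\overline H{}^3$. Those of the second kind map neighborhoods of points of $\Sigma_i$ onto open subsets of $\overline H{}^3_{\theta_i}$, with $\Sigma$ corresponding to the closed axis. The metric is {\bf quasifuchsian} if $(N,\Sigma)$ is the product by $[0,1]$ of a closed surface with marked points.
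\end{df}

Each point of $\dr N$ has a neighborhood which is an open half-space, bounded by a plane orthogonal to the axis if the point is in $\Sigma$. A geodesic which enters such a half-space never leaves it. Removing finitely many of them from $M$ therefore leaves a non-empty, compact, geodesically convex subset. For angles less than $\pi$, the existence of such a subset is taken as the definition in \cite{MS,LS}, and the boundary at infinity is then constructed in \cite[Section 3.2]{MS}.

\paragraph{Earlier results.}
For angles less than $\pi$, Moroianu and Schlenker \cite{MS} proved that the angles and the conformal structure at infinity are \emph{local} parameters. Lecuire and Schlenker \cite[Theorem 1.7]{LS} proved that they are global parameters in the quasifuchsian case. They left open the case of other topological types (see also \cite[Section 8]{KS}), and that of angles between $\pi$ and $2\pi$. We settle the first problem and give a negative answer to the second. To our knowledge neither had been resolved.

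Later work includes the parameterization of hyperbolic ends with particles by Chen and Schlenker \cite{CS}. Without particles, Dular and Schlenker \cite{DS1,DS2} showed that either the bending lamination or the induced metric of the boundary of the convex core determines the manifold. For a \emph{compact} singular locus, local rigidity is due to Hodgson and Kerckhoff \cite{HK} and Bromberg \cite{Br}. Global rigidity of closed cone-manifolds with angles at most $\pi$ is due to Kojima \cite{Ko} and Weiss \cite{We}.

\subsection{Prescribing the conformal structure at infinity}

\paragraph{Deformation spaces.}
Let $\cT$ be the Teichm\"uller space of $\dr N$, marked by the $2n$ endpoints of $\Sigma$. We denote by $d$ its complex dimension, and by $d_T$ and $\|\cdot\|$ the Teichm\"uller distance and norm. (On a product, these are the maxima over the factors.)

\begin{df}
We call:
\begin{itemize}
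\item $\CC_\theta$ the space of convex co-compact metrics with particles of angles $\theta$, up to isotopies of $(N,\Sigma)$, and $\tau:\CC_\theta\to\cT$ the conformal structure at infinity,
\item $\CC$ the union of the $\CC_\theta$ for $\theta\in(0,\pi]^n$, and $\CC_{<\pi}$ their union for $\theta\in(0,\pi)^n$,
\item $\Theta$ the set of $\theta\in(0,\pi)^n$ such that $\theta_i+\theta_j+\theta_k<2\pi$ whenever an embedded sphere in $M$ meets $\Sigma$ transversally in exactly three points, lying on $\Sigma_i,\Sigma_j,\Sigma_k$ (repetitions are allowed).
\end{itemize}
\end{df}

The set $\Theta$ is an open convex polyhedron which contains $(0,2\pi/3)^n$. Let $d_L(g,g')\in[0,\infty]$ be the infimum of $\log\Lambda$, over all $\Lambda$ such that the identity is $\Lambda$-bilipschitz from $g$ to a metric isotopic to $g'$. We give $\CC$ the topology defined by $d_L$. The proof of Proposition \ref{pr:local} shows that it is the usual topology, given locally by the holonomy.

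\paragraph{An Ahlfors--Bers theorem with particles.}

\begin{thm}\label{tm:main}
Suppose that $\CC$ is not empty.
\begin{enumerate}
\item The map $\Phi=(\theta,\tau)$ is a homeomorphism from $\CC_{<\pi}$ onto $\Theta\times\cT$.
\item For each $\theta\in(0,\pi]^n$, either $\CC_\theta$ is empty or $\tau:\CC_\theta\to\cT$ is a homeomorphism.
\end{enumerate}
\end{thm}

For a product, the Fuchsian metrics show that $\CC_\theta\neq\emptyset$ whenever the surface has a hyperbolic metric with cone angles $\theta$. So this contains \cite[Theorem 1.7]{LS}. In general, (1) shows that $\CC\neq\emptyset$ if and only if the orbifold with angles $\pi/2$ along $\Sigma$ has a convex co-compact hyperbolic metric.

\paragraph{A uniform estimate.}
We also obtain an analog of Reimann's theorem, which we believe to be new even for quasifuchsian manifolds with particles.

\begin{thm}\label{tm:lip}
There is an absolute constant $C$, independent of $N$, $\Sigma$ and $\theta\in(0,\pi]^n$, such that
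$$ d_L(g,g')\leq C\,d_T(\tau(g),\tau(g'))\qquad\mbox{for all }g,g'\in\CC_\theta. $$
\end{thm}

\subsection{Angles larger than $\pi$}

\begin{thm}\label{tm:sharp}
Let $\alpha\in(\pi,2\pi)$. Let $(N,\Sigma)$ be the product by $[0,1]$ of a closed surface of large enough genus with $8$ marked points, and let $\theta=(\alpha,\dots,\alpha)$. Then $\tau:\CC_\theta\to\cT$ is not a bijection.
\end{thm}

Together with Theorem \ref{tm:main}, this gives the exact range of validity for equal angles.

\begin{cor}
Let $\alpha\in(0,2\pi)$. Double uniformization holds for all surfaces of genus at least $2$, with any number of particles of angle $\alpha$, if and only if $\alpha\leq\pi$.
\end{cor}

\subsection{Outline of the proofs}

\paragraph{The deformation argument.}
As in \cite{Ko,MS,LS}, we show that $\Phi$ is a covering, and count its sheets at angles for which the metrics are orbifold metrics. In \cite{LS} the covering property comes from a study of the convex core, which uses the product structure. Here we bound instead the speed, for $d_L$, of any lift of a path in $\Theta\times\cT$.

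\paragraph{A maximum principle.}
In the Bianchi gauge, first-order deformations satisfy an elliptic equation whose operator is bounded from below by $1$. The influence of the region at distance $R$ therefore decays like $e^{-R}$ in the $L^2$ norm. This decay is the basis of the inflexibility theorems of Brock and Bromberg \cite{BB1,BB2}. Related weighted estimates, going back to Tian, are used by Hamenst\"adt and J\"ackel \cite{HJ}.

Our main point is that the decay exactly compensates the volume growth allowed by the Bishop--Gromov inequality. A bounded solution is therefore controlled everywhere by its size at infinity, including in the thin part and near the particles. The bound $\pi$ on the angles is what makes the solution bounded. When the angles vary, we lose only the logarithm of the bilipschitz constant, so that Gronwall's lemma applies.

\paragraph{What follows.}
Section \ref{se:sing} deals with the distance between particles, and Section \ref{se:est} with the main estimate. Section \ref{se:local} contains the local theory and a compactness lemma. Theorems \ref{tm:main} and \ref{tm:lip} are proved in Section \ref{se:proof}, and Theorem \ref{tm:sharp} in Section \ref{se:sharp}. Section \ref{se:q} lists some questions.

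\section{The geometry of the singular locus}\label{se:sing}

In this section $g\in\CC$. We show that the inequalities defining $\Theta$ are necessary, and that they keep the particles apart.

\subsection{The universal branched cover}

Let $\Mh$ be the metric completion of the universal cover of $M\setminus\Sigma$. The meridians of $\Sigma$ have non-trivial holonomy, so by the loop theorem they have infinite order. It follows that $\Mh$ is locally modeled on $H^3_\infty$, which is CAT$(-1)$. Being complete and simply connected, $\Mh$ is CAT$(-1)$ \cite[II.4.1]{BH}.

The preimage of $\Sigma$ is a disjoint union of complete geodesics, the \emph{singular lines}. The stabilizer of each is generated by a meridian, and the fixed set of any non-trivial element of this stabilizer is the line itself.

The \emph{tube radius} $R(g)$ is half the infimum of the distances between distinct singular lines. It is positive, because each $\Sigma_i$ has a neighborhood in $N$ isometric to a neighborhood of the closed axis in $\overline H{}^3_{\theta_i}$. The open $R(g)$-neighborhood of $\Sigma$ in $M$ is a disjoint union of tubes on which the coordinates $(r,\varphi,z)$ are defined.

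\subsection{Spheres with three singular points}

\begin{lemma}\label{lm:sphere}
If an embedded sphere meets $\Sigma$ transversally in exactly three points, then the sum of the three cone angles is less than $2\pi$.
\end{lemma}

\begin{proof}
Call those angles $\alpha_1,\alpha_2,\alpha_3$. The sphere provides meridians with $m_1m_2m_3=1$, which fix singular lines $l_1,l_2,l_3$. The lines are distinct: if $l_1=l_2$, then $m_3$ would be $1$ or $m_1^{\pm2}$, and neither generates the stabilizer of a singular line. Since $R(g)>0$, no two of the lines are asymptotic. So there is a triangle $p_1p_2p_3$ of least perimeter with $p_i\in l_i$.

Let $p_3'=m_2p_3=m_1^{-1}p_3$. The triangle $p_1p_2p_3'$ has the same side lengths as $p_1p_2p_3$. We claim that the angles of those two triangles at $p_1$ add up to at least $\alpha_1$. Since $\alpha_1\leq\pi$, we may assume that both are less than $\pi$.

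By the first variation formula, the directions $u_2,u_3$ from $p_1$ to $p_2,p_3$ make supplementary angles with the oriented line $l_1$. The segment from $u_3$ to $u_2$ in the space of directions therefore contains a direction $e$ orthogonal to $l_1$. The claim follows from
$$ \alpha_1=\angle(e,m_1^{-1}e)\leq\angle(e,u_2)+\angle(u_2,m_1^{-1}u_3)+\angle(u_3,e)
=\angle(u_3,u_2)+\angle(u_2,m_1^{-1}u_3). $$
The same argument applies at $p_2$. It also applies at $p_3$ after moving the second triangle by $m_1$, because $m_1p_2=m_3^{-1}p_2$.

The common comparison triangle in $H^2$ thus has angles at least $\alpha_i/2$. In particular it is non-degenerate, and the sum of its angles is less than $\pi$.
\end{proof}

\subsection{Tubes around the particles}

The next lemma is proved by a standard rescaling argument, compare \cite{Ko} and \cite[Section 2.4]{LS}. We use two results from \cite[Chapters 3 and 4]{BP}, on complete orientable cone 3-manifolds whose singular locus is a 1-manifold.
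\begin{itemize}
\item Consider a pointed sequence with constant curvatures in $[-1,0]$ and angles in a compact subset of $(0,\pi]$, whose base points lie in standard (possibly singular) balls of fixed radius. It has a subsequence converging to a cone-manifold in the pointed bilipschitz topology.
\item A non-compact Euclidean cone-manifold, with non-empty singular locus and angles less than $\pi$, is one of the following: the product by $\R$ of an infinite flat cone, a quotient of this product by a screw motion, or the product by $\R$ of a flat sphere with three cone points.
\end{itemize}

\begin{lemma}\label{lm:tube}
For each compact subset $K\subset\Theta$ there is $r_0\in(0,1]$ such that $R(g)\geq r_0$ for all $\theta\in K$ and $g\in\CC_\theta$.
\end{lemma}

\begin{proof}
Suppose that $R(g_j)\to0$, and that the angles of $g_j$ converge to $\theta\in K$. Rescale $g_j$ so that its tube radius is $1$. Take as base point an endpoint of the projection of a common perpendicular to two singular lines, whose length tends to $2$.

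A subsequence converges to a non-compact Euclidean cone-manifold. In this limit, a geodesic leaves the singular locus orthogonally and then returns to it. So the limit is the product by $\R$ of a flat sphere with three cone points. For large $j$, this gives an embedded sphere in $M$ which meets $\Sigma$ in three points, where the corresponding coordinates of $\theta$ add up to $2\pi$. This contradicts $\theta\in\Theta$.
\end{proof}

\section{Estimates on first-order deformations}\label{se:est}

\subsection{Main statement}

We fix $g\in\CC$. The letter $C$ denotes absolute constants, and $\limsup_\infty$ denotes the upper limit as a point leaves all compact subsets of $M$.

\begin{df}
A {\bf standard deformation} of $g$ is a symmetric 2-tensor $h$ on $M\setminus\Sigma$ such that:
\begin{itemize}
\item near each point of $N\setminus\Sigma$, $h=\Lie_vg$ for a vector field $v$ which is smooth up to $\dr N$ and tangent to it,
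\item for some $a\in\R^n$, $h$ is equal, in a neighborhood of each $\Sigma_i$ in $N$, to
$$ h_a:=\Lie_{a_i\varphi\dr_\varphi}g=2a_i\sinh^2r\,d\varphi^2. $$
\end{itemize}
\end{df}

The fields $v$ are unique up to Killing fields. Their differences define a class $[h]\in H^1(M\setminus\Sigma,E)$, where $E$ is the flat bundle of germs of Killing fields. Moreover $\mu=\overline\dr(v|_{\dr N})$ is a well-defined Beltrami differential, with $|\mu|=|a_i|/2$ near the endpoints of $\Sigma_i$. We call $\dot\tau$ its class in $T_{\tau(g)}\cT$, and we set $|a|=\max|a_i|$.

For a symmetric 2-tensor $k$, let
$$ Pk=\nabla^*\nabla k-2k+2(\tr k)g,\qquad \beta k=-\operatorname{div}k+\tfrac12\,d\tr k. $$
We identify vectors and 1-forms, and recall that (see \cite[Sections 1.K and 12.H]{Be})
\begin{equation}\label{eq:einstein}
\beta(\Lie_Xg)=(\nabla^*\nabla+2)X,\qquad
2\frac{d}{dt}\Big|_{t=0}\big(\mathrm{Ric}_{g+tk}+2(g+tk)\big)=Pk-\Lie_{\beta k}g.
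\end{equation}

\begin{prop}\label{pr:est}
Let $h$ be a standard deformation and let $\epsilon>0$. There are smooth vector fields $W$ on $N\setminus\Sigma$ and $X$ on $M\setminus\Sigma$ as follows. The field $W$ is tangent to $\dr N$ and vanishes near $\Sigma$. Both $X$ and $\nabla X$ are bounded, and near $\Sigma$ the component of $X$ orthogonal to $\dr_z$ is $O(r)$. The tensor $h'=h+\Lie_{W+X}g$ has the following properties.
\begin{enumerate}
\item If $a=0$, then $Ph'=0$ and $\sup|h'|\leq C(\|\dot\tau\|+\epsilon)$.
\item If $R(g)\geq r_0$, with $r_0\in(0,1]$, and if $g$ is $\Lambda$-bilipschitz to $g_*\in\CC$, then
$$ \sup|h'|\leq C'\big(\|\dot\tau\|+\epsilon+(1+\log\Lambda)|a|\big), $$
where $C'$ depends only on $r_0$ and $g_*$.
\end{enumerate}
\end{prop}

The proof is in Section \ref{ssc:proofest}, after four lemmas.

\subsection{Analysis on cone-manifolds}

For each type of tensor, let $\cH$ be the completion, in the $H^1$ norm, of the smooth fields with compact support in $M\setminus\Sigma$. Since $\Sigma$ has codimension $2$, it can be cut off locally by functions of arbitrarily small Dirichlet energy. With the Caccioppoli inequality, this has the following consequence. Suppose that $u$ is smooth outside $\Sigma$, and that $u$ and $\nabla^*\nabla u$ are bounded on an open set $U\subset M$. Then $\eta u\in\cH$ for each Lipschitz function $\eta$ with compact support in $U$, and integrations by parts produce no term along $\Sigma$.

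Since the angles are less than $2\pi$, minimizing segments between regular points avoid $\Sigma$. The proofs in polar coordinates of the Bishop--Gromov and Poincar\'e inequalities therefore apply to $M$, and to $H^3_\alpha$ for $\alpha\leq\pi$, with the usual constants. In particular, concentric balls satisfy
\begin{equation}\label{eq:bg}
\vol B_R\leq Ce^{2R}\vol B_1\qquad(R\geq1).
\end{equation}
Volume doubling and the Poincar\'e inequality imply the mean value inequality for subsolutions, by Moser iteration \cite[Chapter 5]{SC}. We apply it to $|u|+b$, using Kato's inequality, and obtain the following. If $u$ is \emph{bounded} on a ball $B_s$, $s\leq1$, and if $|\nabla^*\nabla u|\leq4|u|+b$ on $B_s\setminus\Sigma$ for a constant $b$, then
\begin{equation}\label{eq:mean}
\sup_{B_{s/2}}|u|\leq C\Big((\vol B_s)^{-1/2}\|u\|_{L^2(B_s)}+b\Big).
\end{equation}

\begin{lemma}\label{lm:gauge}
Let $Y$ be a bounded smooth vector field on $M\setminus\Sigma$. The equation $(\nabla^*\nabla+2)X=Y$ has a bounded smooth solution with $\limsup_\infty|X|\leq\limsup_\infty|Y|+\epsilon$.
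\end{lemma}

\begin{proof}
If $Y$ has compact support in $M$, the Lax--Milgram theorem gives a solution $X\in\cH$. Testing the equation against $(1-c/|X|)_+X$, with $c=\frac12\sup|Y|$, shows that $|X|\leq c$. Moreover $X$ tends to $0$ at infinity by (\ref{eq:mean}), since the volumes of the unit balls of $g$ are bounded from below.

For any bounded $Y$, truncation and interior elliptic estimates now give a solution with $|X|\leq\frac12\sup|Y|$. To conclude, write $Y$ as the sum of a field with compact support in $M$ and of a field of norm at most $\limsup_\infty|Y|+\epsilon$.
\end{proof}

\subsection{A maximum principle}

For $p\in M$ and $j\geq0$, we set $A_j(p)=B_{j+1}(p)\setminus B_j(p)$.

\begin{lemma}\label{lm:max}
Let $k$ be a smooth symmetric 2-tensor on $M\setminus\Sigma$, such that $k$ and $f=Pk$ are bounded. For all $p\in M\setminus\Sigma$,
$$ |k(p)|\leq C\Big(\limsup_\infty|k|+\sup|f|+\sum_{j\geq0}e^{-j}\frac{\|f\|_{L^2(A_j(p))}}{(\vol B_1(p))^{1/2}}\Big). $$
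\end{lemma}

\begin{proof}
Let $Q$ be the bilinear form of $P$ on $\cH$. If $u$ is trace-free, smooth and compactly supported in $M\setminus\Sigma$, commuting derivatives gives Koiso's inequality
$$ \int|\nabla u|^2\geq\int\nabla_lu_{ij}\nabla^iu^{lj}=\int\big(|\operatorname{div}u|^2+3|u|^2\big). $$
On multiples of $g$, $P$ acts as $\nabla^*\nabla+4$. So $Q(u,u)\geq\|u\|_{L^2}^2$ on $\cH$. Since also $Q(u,u)\geq\|\nabla u\|_{L^2}^2-2\|u\|_{L^2}^2$, the form $Q$ is coercive.

All balls below are centered at $p$. Let $m=\|k\|_{L^2(B_1)}$, and let $w\in\cH$ be the weak solution of $Pw=1_{B_1}k$. Then $\|w\|_{L^2}\leq m$. Following Agmon \cite{Ag}, we use the weight $\psi=\exp\min(d(p,\cdot),R)$, for $R\geq0$:
$$ \int\psi^2|w|^2\leq Q(\psi w,\psi w)=Q(w,\psi^2w)+\int|d\psi|^2|w|^2\leq e^2m^2+\int_{B_R}\psi^2|w|^2. $$
The integrals over $B_R$ cancel, and we are left with
\begin{equation}\label{eq:decay}
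\|w\|_{L^2(M\setminus B_R)}\leq e^{1-R}m.
\end{equation}

Now let $R\geq2$ be an integer. Let $\eta$ be a $1$-Lipschitz function with values in $[0,1]$, equal to $1$ on $B_R$ and to $0$ outside $B_{R+1}$. Then
$$ m^2=Q(w,\eta k)=\int\eta\langle w,f\rangle+\int_{A_R}\big(\langle\nabla w,d\eta\otimes k\rangle-\langle d\eta\otimes w,\nabla k\rangle\big). $$
Let $A'=B_{R+2}\setminus B_{R-1}$. The Caccioppoli inequality gives
$$ \|\nabla w\|_{L^2(A_R)}\leq C\|w\|_{L^2(A')},\qquad \|\nabla k\|_{L^2(A_R)}\leq C\big(\|k\|_{L^2(A')}+\|f\|_{L^2(A')}\big). $$
Using (\ref{eq:decay}), we obtain
$$ m\leq C\sum_{j\geq0}e^{-j}\|f\|_{L^2(A_j)}+Ce^{-R}\|k\|_{L^2(A')}. $$
By (\ref{eq:bg}), the last term is at most $C(\vol B_1)^{1/2}\sup_{A'}|k|$. We let $R\to\infty$ and apply (\ref{eq:mean}).
\end{proof}

\subsection{Harmonic vector fields near a particle}

The next lemma provides the boundedness required in Lemma \ref{lm:max}. It is the step of the estimate where the angles must be at most $\pi$.

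\begin{lemma}\label{lm:axis}
Let $\alpha\leq\pi$ and $s\leq1$, and let $U_s=\{0<r<s,\ |z|<s\}\subset H^3_\alpha$. Suppose that $(\nabla^*\nabla+2)X=0$ and $|X|\leq1$ on $U_s$. Then on $U_{s/2}$ we have $|\nabla X|\leq C_s$, and the component of $X$ orthogonal to $\dr_z$ has norm at most $C_sr$. The constant $C_s$ depends only on $s$.
\end{lemma}

\begin{proof}
After passing to a finite cyclic cover, we may assume that $\alpha\in(\pi/2,\pi]$. We view $X$ as an $\R^3$-valued function, using the orthonormal frame $(e_r,e_\varphi,e_z)$. This frame is invariant under the Killing fields $\dr_\varphi$ and $\dr_z$.

The difference quotients of $X$ along those two fields are bounded solutions of the same equation. Their $L^2$ norms on a smaller cylinder are uniformly bounded, by the Caccioppoli inequality for $X$. So (\ref{eq:mean}) bounds $\dr_\varphi X$ and $\dr_zX$. By induction, each $\dr_\varphi^i\dr_z^jX$ is bounded on $U_{3s/4}$. Interior estimates on balls of radius comparable to $r$ then bound each $r\dr_r\dr_\varphi^iX$ on $U_{s/2}$.

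Let $J$ and $J'$ be the infinitesimal rotations of the planes $(e_r,e_\varphi)$ and $(e_r,e_z)$. The equation reads
$$ \dr_r^2X+(\coth r+\tanh r)\dr_rX+\frac{(\dr_\varphi+\cosh r\,J)^2X}{\sinh^2r}+\frac{(\dr_z+\sinh r\,J')^2X}{\cosh^2r}=2X. $$
Fix $z$, and set $t=\log r$ and $A=-(\dr_\varphi+J)^2$. The previous bounds show that
\begin{equation}\label{eq:ode}
\dr_t^2X-AX=O(e^{2t})
\end{equation}
in every Sobolev norm on the circle $\R/\alpha\Z$.

The eigenvalues of $A$ are $(2\pi j/\alpha)^2$ and $(2\pi j/\alpha\pm1)^2$, for $j\in\Z$. Since $2\pi/\alpha\geq2$, the kernel of $A$ consists of the constant multiples of $e_z$, and $A\geq1$ on its orthogonal complement. Let $X_1$ be the projection of $X$ on this complement, and let $y(t)$ be any Sobolev norm of $X_1$. Then $y$ is bounded, and $y''\geq y-ce^{2t}$ in the sense of distributions, for some constant $c$. Comparison with $c'e^t-\frac c3e^{2t}$, for $c'$ large, gives $y=O(e^t)$.

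So $X_1$ and its derivatives in $\varphi$ are $O(r)$. Equation (\ref{eq:ode}) now gives $\dr_t^2X=O(e^t)$, and therefore $\dr_tX=O(e^t)$ because $X$ is bounded. As $Je_z=0$, the three components
$$ \dr_rX,\qquad\frac{(\dr_\varphi+\cosh r\,J)X}{\sinh r},\qquad\frac{(\dr_z+\sinh r\,J')X}{\cosh r} $$
of $\nabla X$ are bounded. All constants depend only on $s$.
\end{proof}

\subsection{Normalization at infinity}

Let $x$ be a defining function for the boundary of $N\setminus\Sigma$. The metric $\bar g=x^2g$ is smooth up to the boundary, and $|dx|_{\bar g}=1$ there. For a standard deformation $h$, the tensor
$$ x^2h=\Lie_v\bar g-2x^{-1}dx(v)\,\bar g $$
is also smooth up to the boundary. So $|h|$ extends continuously to $\dr N\setminus\Sigma$.

\begin{lemma}\label{lm:infinity}
There is a smooth vector field $W$, tangent to $\dr N$ and vanishing near $\Sigma$, such that $|h+\Lie_Wg|\leq C(\|\dot\tau\|+|a|+\epsilon)$ on $\dr N\setminus\Sigma$.
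\end{lemma}

\begin{proof}
Write $\mu=\mu_1+\mu_2$, where $|\mu_1|\leq|a|$ and $\mu_2$ is smooth with compact support in $\dr N\setminus\Sigma$. Consider the differentials $\overline\dr W_1$, for smooth vector fields $W_1$ with compact support in $\dr N\setminus\Sigma$. By Weyl's lemma, the finite measures which annihilate them are the integrable holomorphic quadratic differentials. By the Hahn--Banach theorem, the infimum of $\sup|\mu_2+\overline\dr W_1|$ is thus the Teichm\"uller norm of the class of $\mu_2$, which is at most $\|\dot\tau\|+|a|$. After extending a suitable $W_1$ to $N$ and adding $\Lie_{W_1}g$ to $h$, we may assume that $|\mu|\leq\|\dot\tau\|+2|a|+\epsilon$.

On the boundary, the $dx^2$ component of $x^2h$ vanishes, as one sees in an upper half-space chart. The trace-free part of its restriction to $T\dr N$ has eigenvalues $\pm2|\mu|$. If $Z$ is a smooth vector field on $N\setminus\Sigma$, adding $\Lie_{xZ}g$ to $h$ changes the boundary value of $x^2h$ by
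$$ dx\otimes\bar g(Z,\cdot)+\bar g(Z,\cdot)\otimes dx-2dx(Z)\,\bar g. $$
So there is a unique choice of $Z$ along the boundary which cancels the mixed component and the tangential trace.

We multiply this $Z$ by a cut-off function which vanishes near the marked points, and which differs from $1$ only where $h=h_a$. We then extend it to a field vanishing near $\Sigma$. Since $|h_a|\leq2|a|$, the field $W=W_1+xZ$ has the required property.
\end{proof}

\subsection{Proof of Proposition \ref{pr:est}}\label{ssc:proofest}

Let $W$ be given by Lemma \ref{lm:infinity}. In case (2), let $\chi(r)$ be a cut-off function equal to $1$ for $r\leq r_0/2$ and supported in $r<r_0$, and let $s=r_0/2$. In case (1) we set $\chi h_a=0$ and $s=1$, and all constants $C'$ below are then absolute.

The tensor $k_0=h+\Lie_Wg-\chi h_a$ vanishes on a tube of positive radius around $\Sigma$. Outside a compact set, it vanishes on the tube of radius $s$. We claim that
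\begin{equation}\label{eq:k0}
\limsup_\infty\,(|k_0|+|\nabla k_0|)\leq C'(\|\dot\tau\|+|a|+\epsilon).
\end{equation}
Near the endpoints of $\Sigma$ this holds because $k_0=(1-\chi)h_a$. Near another point of $\dr N$, use upper half-space coordinates with height $x$, and the frame $(x\dr_i)$. The connection coefficients in this frame are constant. The components of $k_0$ are smooth up to the boundary, so their derivatives along the frame tend to $0$. The claim then follows from Lemma \ref{lm:infinity}.

Let $X$ be given by Lemma \ref{lm:gauge} for $Y=-\beta k_0$, and let $k=k_0+\Lie_Xg$. We apply Lemma \ref{lm:axis} near $\Sigma$, and interior gradient estimates elsewhere. They show that $X$ has the stated properties, so that $k$ is bounded. Applied at scale $s$ outside large compact sets, they also give, with (\ref{eq:k0}),
$$ \limsup_\infty|k|\leq C'(\|\dot\tau\|+|a|+\epsilon). $$

By (\ref{eq:einstein}), $\beta k=0$. Both $h'=k+\chi h_a$ and $h_a$ are locally Lie derivatives of $g$, so they solve the linearized Einstein equation. It follows that
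$$ f:=Pk=-P(\chi h_a)+\Lie_{\beta(\chi h_a)}g $$
is supported where $d\chi\neq0$, and that $|f|\leq C'|a|$. In case (1), $f=0$ and $h'=k$, so Lemma \ref{lm:max} gives the result.

In case (2) it remains to bound the series in Lemma \ref{lm:max}. By (\ref{eq:bg}), each of its terms is at most $C'|a|$. A second bound comes from the comparison with $g_*$. For $g_*$, balls of radius $t\leq1$ have volume at least $t^3/C'$. Moreover, the intersection of $\Sigma$ with any ball of radius $R$ has length at most $C'(1+R)$, because each end of a particle is a minimizing ray. So, for $g$,
$$ \vol B_1(p)\geq\Lambda^{-6}/C',\qquad \operatorname{length}(\Sigma\cap B_{j+2}(p))\leq C'\Lambda^2(1+j). $$
Since $f$ is supported in the tube of radius $r_0$, the series is at most
$$ C'|a|\sum_{j\geq0}\min\big(1,\Lambda^4(1+j)^{1/2}e^{-j}\big)\leq C'|a|(1+\log\Lambda). $$
As $|h'|\leq|k|+2|a|$, this proves the proposition. \qed

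\section{Local deformations and compactness}\label{se:local}

In this section we show that $\Phi$ is a local homeomorphism, and that bounded subsets of $(\CC,d_L)$ are relatively compact.

\subsection{Deforming the holonomy}

Let $N_0$ be the complement of an open tubular neighborhood of $\Sigma$ in $N$, and let $\cR=\mathrm{Hom}(\pi_1N_0,SL_2(\C))$. Since $N_0$ has the homotopy type of a 2-complex, $\pi_1N_0$ has a presentation of deficiency $1-\chi(N_0)$. We have $\chi(N_0)=\frac12\chi(\dr N)-n$ and $d=-\frac32\chi(\dr N)+2n$. So every irreducible component of $\cR$ has complex dimension at least
\begin{equation}\label{eq:dim}
3-3\chi(N_0)=3+d+n.
\end{equation}

Let $g$ be a convex co-compact metric with particles, with angles $\theta\in(0,2\pi)^n$. A spin structure gives a lift $\rho\in\cR$ of its holonomy. Let $\cR_e$ be a small neighborhood of $\rho$ in the set of representations for which the meridians are elliptic. We need the following form of the Ehresmann--Thurston principle.

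\begin{lemma}\label{lm:family}
There are convex co-compact metrics with particles $g(\rho')$, for $\rho'\in\cR_e$, with holonomy $\rho'$ and with $g(\rho)=g$, as follows.
\begin{enumerate}
\item In a fixed neighborhood of $\Sigma_i$ in $N$, $g(\rho')=dr^2+(\theta_i'/\theta_i)^2\sinh^2r\,d\varphi^2+\cosh^2r\,dz^2$, where $\theta_i'$ is the rotation angle of the meridian.
\item The metric $x^2g(\rho')$ is smooth on $N\setminus\Sigma$. It depends continuously on $\rho'$, and smoothly along smooth families.
\item The point $\tau(g(\rho'))$ varies smoothly along smooth families. It is holomorphic in $\rho'$ on the subset where $\theta'=\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be the developing map of $g$, from the universal cover of $N\setminus\Sigma$ to $\overline H{}^3$. We construct a smooth map $u$ from this cover to $SL_2(\C)$, such that $u(\gamma p)=\rho'(\gamma)u(p)\rho(\gamma)^{-1}$.

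Near a lift of $\Sigma_i$, with meridian $m_i$, we take $u=c_i\exp((\theta_i'/\theta_i-1)\varphi\,\dr_\varphi)$. Here $\dr_\varphi$ is seen as an element of the Lie algebra, and $c_i$ is close to $1$ and sends the axis of $\rho(m_i)$ to that of $\rho'(m_i)$. We cover the rest of $N$ by finitely many simply connected open sets, and take $u=1$ on one lift of each. We patch these local solutions one at a time, by the formula $u_1\exp(\eta\log(u_1^{-1}u_2))$ with fixed cut-off functions $\eta$.

The map $D'(p)=u(p)D(p)$ is $\rho'$-equivariant and sends the boundary to the sphere at infinity. Near $\Sigma$ it induces the metric in (1). On a compact fundamental domain for the remaining part, it is $C^1$-close to $D$, hence a local diffeomorphism. We let $g(\rho')$ be the induced metric.

Point (2) is clear. For (3), the Beltrami coefficient of $D'$ with respect to $D$ on the boundary varies smoothly in $L^\infty$. When $\theta'=\theta$ it is holomorphic in $\rho'$, because the $c_i$, and then $u$, can be chosen holomorphic in $\rho'$.
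\end{proof}

By (1) and (2), the map $\rho'\mapsto g(\rho')$ is continuous for $d_L$. The derivative of $g(\rho')$ along a smooth path through $\rho$ is a standard deformation, with $a_i=\dot\theta_i/\theta_i$, and $\dot\tau$ is the derivative of $\tau$.

The same construction can be done at first order. Consider a class in $H^1(M\setminus\Sigma,E)$ along which the traces of the meridians have zero derivative. Its restriction to each meridian is trivial, since the meridians are non-trivial rotations. It is therefore the class of a standard deformation with $a=0$.

\begin{lemma}\label{lm:speed}
Suppose that $g\in\CC$, and let $g_t=g(\rho_t)$ for a smooth path with $\rho_0=\rho$. Then $\limsup_{t\to0}d_L(g,g_t)/|t|$ is at most $C\|\dot\tau\|$ if $a=0$. Under the hypotheses of Proposition \ref{pr:est}(2), it is at most $C'(\|\dot\tau\|+(1+\log\Lambda)|a|)$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{pr:est} to $h=\dot g_0$. After pulling back $g_t$ by the flow of $W$ at time $t$, we may assume that $W=0$.

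The flow $\phi_t$ of $X$ is complete on $M\setminus\Sigma$, because $X$ is bounded and $dr(X)=O(r)$. It is bilipschitz and moves points by a bounded distance. So it extends to an isotopy of $(N,\Sigma)$ which is the identity on $\dr N$.

The tensors $g_t-g$, $\dot g_t-\dot g_0$ and $\nabla_X(g_t-g)$ are $O(t)$, uniformly on $M\setminus\Sigma$. For the last one, note that near $\Sigma$ the only non-zero derivative of $g_t-g$ is along $e_\varphi$. It is $O(t\coth r)$, while $\langle X,e_\varphi\rangle$ is bounded and $O(r)$. Therefore
$$ \frac d{dt}\phi_t^*g_t=\phi_t^*(\dot g_t+\Lie_Xg_t)=\phi_t^*(h'+O(t)). $$
It follows that $d_L(g,g_t)\leq|t|\sup|h'|+O(t^2)$. We conclude by letting $\epsilon\to0$.
\end{proof}

\subsection{A compactness lemma}

\begin{lemma}\label{lm:compact}
Let $g_*$ and $g_j$, $j\geq1$, be metrics in $\CC$. Suppose that the identity is $\Lambda_j$-bilipschitz from $g_*$ to $g_j$, with $(\Lambda_j)$ bounded. After taking a subsequence, there is $g\in\CC$, with holonomy $\rho$, such that:
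\begin{enumerate}
\item the $g_j$ have holonomies $\rho_j\in\cR$ converging to $\rho$,
\item for large $j$, $g_j$ is isotopic to $g(\rho_j)$, and this remains true if the $\rho_j$ are conjugated by elements tending to $1$.
\end{enumerate}
If $\Lambda_j\to1$, then $g=g_*$.
\end{lemma}

\begin{proof}
We first find charts for the $g_j$ with fixed domains. Let $q\in N$, and let $U''$ be a neighborhood of $q$ which is a standard ball or half-space for $g_*$. We take it disjoint from $\Sigma$ if $q\notin\Sigma$, and invariant under rotations around the axis otherwise. Its lifts to $\Mh$ are convex for $g_*$.

The $g_j$-geodesics of $\Mh$ are uniform quasi-geodesics for $g_*$. So there are smaller neighborhoods $U\subset U'\subset U''$ of the same kind, independent of $j$, whose nested lifts have the following property. Each $g_j$-geodesic with endpoints in $\widehat U$ stays in $\widehat U'$, and each one with endpoints in $\widehat U'$ stays in $\widehat U''$. For balls this follows from the triangle inequality, and for half-spaces from the Morse lemma \cite[III.H.1.7]{BH}.

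Fix $o\in\widehat U$, on the singular line if $q\in\Sigma$. A $g_j$-geodesic from $o$ to a point of $\widehat U'$ either lies in this line, or contains no singular point other than possibly $o$. Polar coordinates at $o$ therefore define a local isometry from $(\widehat U',g_j)$ to $H^3$ or to $H^3_\infty$. It sends geodesics to geodesics, so it preserves distances on $\widehat U$. It also commutes with the meridian. We obtain a chart for $g_j$, defined on all of $U$, which is $\Lambda_j$-bilipschitz with respect to the chart for $g_*$.

Comparing small circles around $\Sigma$ shows that the angles of the $g_j$ are bounded away from $0$. We may assume that they converge. After rescaling $\varphi$, our charts are uniformly bilipschitz embeddings in $H^3$ of a ball or half-space, which send $o$ to a fixed point. By the Arzel\`a--Ascoli theorem and the Morse lemma, a subsequence converges uniformly as maps to the closed ball. The limit is an embedding which sends exactly the ideal points to ideal points. It is open by invariance of domain.

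Cover $N$ by finitely many such sets $U$. The transition maps between the limit charts are limits of local isometries, so these charts define a metric $g\in\CC$. If $\Lambda_j\to1$ they are isometric for $g_*$, so that $g=g_*$. The $g_j$ have developing maps $D_j$ converging to a developing map $D$ of $g$, and (1) follows.

The developing maps $D_j'$ of the metrics $g(\rho_j)$ also converge to $D$, and $D_j$ and $D_j'$ have the same holonomy. Near $\Sigma$ both factor through singular charts, around the axis of the same rotation, and these charts have the same limit. So, for large $j$, the branches of $(D_j')^{-1}\circ D_j$ close to the identity patch together to a map of $(N,\Sigma)$. This map is a local isometry from $g_j$ to $g(\rho_j)$, and it tends uniformly to the identity. It is a covering of degree one, hence a homeomorphism. It is isotopic to the identity, because the group of homeomorphisms of $(N,\Sigma)$ is locally contractible \cite{EK}. Composing the $D_j$ with isometries tending to $1$ does not affect this argument.
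\end{proof}

\subsection{Local parameterization}

For angles less than $\pi$, the next statement is the theorem of Moroianu and Schlenker \cite{MS}. We deduce it from Proposition \ref{pr:est}, in order to include the angle $\pi$.

\begin{prop}\label{pr:local}
The space $\CC$ is Hausdorff, and $\Phi:\CC\to(0,\pi]^n\times\cT$ is a local homeomorphism. Near $g\in\CC$ its inverse has the form $g(\rho')$, where $\rho'$ is a smooth function of $(\theta,\tau)$.
\end{prop}

\begin{proof}
Let $h$ be a standard deformation with $a=0$ and $\dot\tau=0$. By Proposition \ref{pr:est}(1), its class is represented by solutions of $Ph'=0$ with $\sup|h'|$ arbitrarily small. Then $\nabla h'$ is also small on compact subsets of $M\setminus\Sigma$. The class $[h]$ is represented by a closed $E$-valued 1-form whose coefficients are linear in $h'$ and $\nabla h'$, see \cite{HK}. Its periods are thus arbitrarily small, and $[h]=0$.

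Consider the subspace of $H^1(M\setminus\Sigma,E)$ on which the traces of the $n$ meridians have zero derivative. Choose for its elements standard representatives with $a=0$, depending $\R$-linearly on the class. We have just seen that $\dot\tau$ is then injective on this subspace. Hence $\dim_\C H^1\leq d+n$, and the space of cocycles has dimension at most $3+d+n$.

In view of (\ref{eq:dim}), all these inequalities are equalities. So $\cR$ is smooth at $\rho$, the conjugacy orbit of $\rho$ has dimension $3$, and the traces of the meridians define a submersion to $\C^n$. Thus $\cR_e$ is a manifold, and a small slice $\cS\subset\cR_e$ transverse to the orbit has real dimension $2d+n$. By the first paragraph, $\rho'\mapsto\Phi(g(\rho'))$ has injective differential on $\cS$ at $\rho$. After shrinking $\cS$, it is a diffeomorphism onto a neighborhood of $\Phi(g)$ in $\R^n\times\cT$.

By Lemma \ref{lm:compact}, a sequence with $d_L(g,g_j)\to0$ is eventually of the form $g(\rho_j)$, with $\rho_j\in\cS$ and $\rho_j\to\rho$. So $\Phi$ is continuous, and the metrics $g(\rho')$, for $\rho'\in\cS$ with angles at most $\pi$, form a neighborhood of $g$ in $\CC$. For a constant sequence, the injectivity of $\Phi$ on $\cS$ forces $\rho_j=\rho$. So $d_L$ separates points.
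\end{proof}

\section{The global parameterization}\label{se:proof}

We now prove Theorems \ref{tm:main} and \ref{tm:lip}. We assume that $\CC\neq\emptyset$. Then $\CC_{<\pi}\neq\emptyset$ by Proposition \ref{pr:local}, and $\Phi(\CC_{<\pi})\subset\Theta\times\cT$ by Lemma \ref{lm:sphere}.

\subsection{Lifting paths}

\begin{lemma}\label{lm:lift}
Each connected component of $\CC_{<\pi}$ is mapped homeomorphically onto $\Theta\times\cT$ by $\Phi$. For $\theta\in(0,\pi]^n$, each connected component of $\CC_\theta$ is mapped homeomorphically onto $\cT$ by $\tau$, and the inverse map is $C$-Lipschitz.
\end{lemma}

\begin{proof}
Let $c:[0,1]\to\Theta\times\cT$ be a smooth path, and let $(g_t)_{t\in[0,T)}$ be a continuous lift of its restriction to $[0,T)$. Lemma \ref{lm:tube} bounds $R(g_t)$ from below. Let $\delta(t)=d_L(g_0,g_t)$. By Proposition \ref{pr:local} we can apply Lemma \ref{lm:speed} at each time $t$, with $g_*=g_0$ and $\log\Lambda=\delta(t)+1$. The upper Dini derivative of the continuous function $\delta$ therefore satisfies
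$$ D^+\delta\leq C''(1+\delta), $$
where $C''$ depends only on $c$ and $g_0$. By Gronwall's lemma, $\delta$ is bounded on $[0,T)$.

By Lemma \ref{lm:compact}, $(g_t)$ has an accumulation point in $\CC$ as $t\to T$. This point lies above $c(T)$. Since $\Phi$ is a homeomorphism near it, the lift extends to $T$, and beyond $T$ if $T<1$. So all smooth paths can be lifted.

The space $\Theta\times\cT$ is diffeomorphic to a Euclidean space. Lifting the rays from $\Phi(g_0)$ gives a continuous section through $g_0$, whose image is open and closed. This proves the first assertion.

For fixed $\theta$, we argue in the same way with the first bound of Lemma \ref{lm:speed}, which does not involve the tube radius. It shows that $d_L(g_0,g_t)$ is at most $C$ times the Teichm\"uller length of the path, which also gives the Lipschitz estimate.
\end{proof}

\subsection{Orbifold angles}

We use Marden's isomorphism theorem \cite[Theorem 8.1]{Ma} in the following form; groups with torsion are handled by passing to subgroups of finite index. Let $\Gamma,\Gamma'$ be non-elementary convex co-compact Kleinian groups, with non-empty domains of discontinuity $\Omega,\Omega'$. If a homeomorphism $H^3\cup\Omega\to H^3\cup\Omega'$ conjugates $\Gamma$ to $\Gamma'$ and is conformal on $\Omega$, then it agrees on $\Omega$ with a M\"obius transformation.

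\begin{lemma}\label{lm:orbifold}
For $\theta=(\pi/2,\dots,\pi/2)$, the map $\tau:\CC_\theta\to\cT$ is injective.
\end{lemma}

\begin{proof}
Suppose that $\tau(g)=\tau(g')$. After an isotopy, $g$ and $g'$ induce the same conformal structure on $\dr N$. Both are orbifold metrics. Marden's theorem, applied to a lift of the identity, gives an isometry $F:(N,g)\to(N,g')$ which is the identity on $\dr N$. It remains to show that $F$ is isotopic to the identity as a homeomorphism of $(N,\Sigma)$.

For each integer $q\geq4$, Lemma \ref{lm:lift} provides a metric with all angles equal to $2\pi/q$. It identifies $N$ with $(H^3\cup\Omega_q)/\Gamma_q$, where $\Gamma_q$ is the quotient of $\pi_1N_0$ by the $q$-th powers of the meridians. Lift $F$ to $H^3\cup\Omega_q$, so that it fixes a point above a given $p\in\dr N\setminus\Sigma$. This lift is conformal on $\Omega_q$, and it is the identity on a neighborhood of that point in $\Omega_q$. By Marden's theorem it is the identity on all of $\Omega_q$.

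Let $\gamma$ be a path in $N\setminus\Sigma$ from $p$ to a point of $\dr N$. We have shown that the loop $\gamma\cdot F(\gamma)^{-1}$ is trivial in every $\Gamma_q$. Each finite quotient of $\pi_1N_0$ factors through some $\Gamma_q$, and $\pi_1N_0$ is residually finite \cite{He}. So $F(\gamma)$ is homotopic to $\gamma$ in $N\setminus\Sigma$, with fixed endpoints.

After an isotopy relative to $\dr N$, we may assume that $F$ preserves $N_0$. On the annulus around each $\Sigma_i$, it is then isotopic to a power of a Dehn twist. This power is zero, by the previous paragraph applied to an arc crossing the annulus, because meridians have infinite order. So we may assume that $F$ is the identity on $\dr N_0$ and on the tubes.

The manifold $N_0$ is irreducible. Indeed, an embedded sphere in its interior lifts to a sphere in $H^3$, and the ball bounded by this lift has trivial stabilizer in $\Gamma_4$ and is disjoint from its translates. As $\pi_1N_0$ is infinite, $N_0$ is aspherical. Since $F$ preserves the homotopy classes of paths with endpoints on $\dr N_0$, it is homotopic to the identity relative to $\dr N_0$. A homeomorphism of a Haken manifold with this property is isotopic to the identity relative to the boundary \cite[Theorem 7.1]{Wa}.
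\end{proof}

\subsection{Proof of Theorems \ref{tm:main} and \ref{tm:lip}}

By Lemmas \ref{lm:lift} and \ref{lm:orbifold}, $\CC_{<\pi}$ has exactly one connected component. This proves part (1) of Theorem \ref{tm:main}.

Let $\theta\in(0,\pi]^n$, and suppose that two distinct points of $\CC_\theta$ have the same conformal structure $\tau_0$. By Proposition \ref{pr:local}, they have disjoint neighborhoods whose images both contain $(t\theta,\tau_0)$, for $t<1$ close to $1$. This contradicts part (1). So $\CC_\theta$ has at most one connected component, and Lemma \ref{lm:lift} gives both part (2) and Theorem \ref{tm:lip}. \qed

\section{Colliding particles}\label{se:sharp}

We fix $\alpha\in(\pi,2\pi)$. We first show that two particles of angle $\alpha$ can collide while the conformal structure at infinity converges. Collisions of closed singular curves were exhibited, by a different construction, by Yoshida \cite{Yo}.

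\subsection{A degenerating family}

\begin{lemma}\label{lm:collision}
Let $(N,\Sigma)$ and $\theta$ be as in Theorem \ref{tm:sharp}. For small $s>0$ there are metrics $g_s\in\CC_\theta$ in which two distinct particles are at distance at most $2s$, and such that $\tau(g_s)$ converges in $\cT$ as $s\to0$.
\end{lemma}

\begin{proof}
In the ball model of $H^3$, consider two closed wedges of angle $2\pi-\alpha<\pi$. The first has the first coordinate axis as its edge, and is bisected by the upper half of the third axis. The second has the second coordinate axis as its edge, and is bisected by the lower half of the third axis. Translate them along the third axis by a distance $s\geq0$, the first upwards and the second downwards. For $s>0$ they are disjoint, and their edges are at distance $2s$. Their traces on the sphere at infinity are disjoint \emph{for all $s\geq0$}.

Remove the interiors of the wedges from $\overline H{}^3$, and glue the two faces of each by the rotation around its edge. Call the result $Y_s$. For $s>0$ it is a ball with two particles of angle $\alpha$. Its boundary $\dr Y_s$ is a sphere carrying a M\"obius structure with four cone points. This structure depends continuously on $s$, including at $s=0$.

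Each pair of glued faces gives a disk bounded by a particle and by an arc of $\dr Y_s$, which we call a seam. These two disks are disjoint for $s>0$. Choose a smooth Jordan curve $c\subset\dr Y_0$ which avoids the cone points and crosses each seam exactly once, transversally, and carry it continuously to $\dr Y_s$. For $s>0$, the two disks show that $Y_s$ is homeomorphic to the product by $[0,1]$ of a disk with two marked points, with $c$ at height $1/2$.

For $s=0$ the gluing rotations fix the center of the ball, so $\dr Y_0$ has a spherical metric. Place $2m$ points along $c$ with equal spacing $\eta$, and consider the disks of radius $\eta/\sqrt2$ centered at them. As $m\to\infty$, consecutive disks converge after rescaling to a straight row of Euclidean disks. In this row, neighbors are orthogonal and all other pairs have disjoint closures.

The circles orthogonal to two disjoint circles form a pencil which depends continuously on them. So, for any large $m$, we can perturb the even-numbered disks to make each of them orthogonal to its two neighbors. For the same reason, this necklace of disks extends to a continuous family of necklaces in $\dr Y_s$, for small $s\geq0$, with the same properties. For $m$ large, the disks bound half-spaces in $Y_s$ which avoid the particles and their common perpendicular. Two of these half-spaces meet only if they are neighbors.

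Remove the half-spaces. For $s>0$, what remains is the product by $[0,1]$ of a $2m$-gon with two marked points. Its lateral faces are totally geodesic and meet at right angles. Double it along the even-numbered faces, and then double the result along its totally geodesic boundary. This creates no new singularity. We obtain a quasifuchsian metric $g_s$ with $8$ particles of angle $\alpha$. The underlying surface has Euler characteristic $4-4m+2m$, so its genus is $m-1$.

We choose the identifications with $(N,\Sigma)$ continuously in $s$. The boundary at infinity of $g_s$ is glued from copies of the two polygons in $\dr Y_s$ complementary to the necklace. These polygons, with their marked points, vary continuously up to $s=0$. So $\tau(g_s)$ converges.
\end{proof}

\subsection{Proof of Theorem \ref{tm:sharp}}

Suppose that $\tau:\CC_\theta\to\cT$ is a bijection. Let $g\in\CC_\theta$ be such that $\tau(g)=\lim\tau(g_s)$, and let $\rho$ be its holonomy. Let $\cR_\theta$ be a small neighborhood of $\rho$ in the analytic subset of $\cR$ where the meridians have the same traces as for $\rho$. By (\ref{eq:dim}), its dimension at $\rho$ is at least $d+3$.

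Lemma \ref{lm:family}, which holds for all angles less than $2\pi$, gives a holomorphic map $\rho'\mapsto\tau(g(\rho'))$ from $\cR_\theta$ to $\cT$. We take $\cR_\theta$ small enough for all the $g(\rho')$ to be $2$-bilipschitz to $g$.

Since $\tau$ is injective, two points in the same fiber of this map are conjugate as representations in $PSL_2(\C)$. So the fibers have dimension at most $3$. Cutting $\cR_\theta$ by three generic hyperplanes through $\rho$ gives an analytic germ of dimension at least $d$, on which the map is finite. As $\dim_\C\cT=d$, its image contains a neighborhood of $\tau(g)$.

By injectivity again, $g_s$ is isotopic to one of the $g(\rho')$ for all small $s$. The distance between any two distinct particles of $g_s$ is then bounded from below, independently of $s$. This contradicts Lemma \ref{lm:collision}. \qed

\section{Some questions}\label{se:q}

\paragraph{The optimal constant.}
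The constant in Theorem \ref{tm:lip} comes from Moser iteration, and we have not tried to compute it.

\begin{question}
Does Reimann's bound $K^{3/2}$ hold for manifolds with particles of angles at most $\pi$?
\end{question}

\paragraph{Large angles.}
Theorem \ref{tm:sharp} shows that existence and uniqueness cannot both hold beyond $\pi$, but it does not say which one fails. It also uses several particles.

\begin{question}
Is $\tau$ injective for angles in $(\pi,2\pi)$? For which angles does double uniformization hold with a single particle?
\end{question}

\paragraph{The convex core.}
The Ahlfors--Bers theorem is among the ingredients of \cite{DS1,DS2}, and Theorem \ref{tm:main} provides it for all topological types with particles.

\begin{question}
Outside the Fuchsian case, is a convex co-compact metric with particles of given angles less than $\pi$ determined by the bending lamination of the boundary of its convex core? Is it determined by the induced metric?
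\end{question}

In the quasifuchsian case these last questions were asked in \cite{LS}.

\end{document}
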